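\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\title{Explicit methods with linear memory approaching the zeros of a monotone operator at arbitrarily high polynomial rates}
\author{Claude}
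\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Inertial schemes for monotone equations can converge very fast when their steps are implicit. We ask how fast a method can be if it only evaluates the operator and, like an inertial scheme, stores only a few vectors. For every integer $p\ge1$ we give a randomized method which solves any bounded monotone variational inequality on the unit ball of $\R^d$ to accuracy $\eps$, using $O(pd\log(d/\eps))$ bits of memory and $(d\log(d/\eps))^{O(p)}\eps^{-1/p}$ evaluations. No smoothness, or even continuity, is assumed. With $O(d\log^{3/2}(d/\eps))$ bits, the dependence on $1/\eps$ becomes subpolynomial.

In particular, the memory of the subgradient method suffices, up to a constant factor, to replace the exponent $2$ in its complexity $\eps^{-2}$ by any positive number, at a price polynomial in the dimension. This is known to be impossible for feasibility problems given by a separation oracle.

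The main tool is a dense $d\times d$ preconditioner which is described by $O(d)$ numbers and is recovered, whenever it is needed, from values of the operator near one suitably chosen point.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Problem statement and motivation}

Let $V$ be a monotone operator on $\R^d$. We consider the equation
\begin{equation}\label{eq:problem}
V(z_*)=0
\end{equation}
and the weak variational inequality on the closed unit ball $\B$,
\begin{equation}\label{eq:vi}
\ip{V(u)}{u-z_*}\ge0\qquad\forall u\in\B .
\end{equation}
These problems include convex minimization, convex-concave saddle point problems, and fixed point problems for nonexpansive maps. After rescaling we may assume that $V$ maps $\B$ into $\B$.

Bo\c t, Hulett and Nguyen \cite{BHN} approach \eqref{eq:problem}, for continuous $V$, through the system
\[
\ddot z(t)+\frac{\alpha}{t^r}\dot z(t)+\theta t^r\beta(t)\frac{d}{dt}V(z(t))+\beta(t)V(z(t))=0
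\]
and an implicit discretization of it. When $r<1$, the rescaling $\beta$ may grow like $\exp(ct^{1-r})$, and the residual decays correspondingly fast. However, the $k$-th implicit step is a resolvent of $V$ whose parameter has order $k^r\beta_k$. Computing it by a standard explicit method costs a power of $\beta_k$, so the gain disappears when evaluations of $V$ are counted.

Inertial methods are attractive because they need only values of the operator and a few stored vectors. Cutting plane methods converge linearly, but they store a matrix. This leads to the question behind the present work: \emph{how much of the speed of implicit schemes can be reached by an explicit method whose memory is linear in the dimension?}

\subsection{Previous and related methods}

For Lipschitz operators, the anchored extragradient method \cite{YoonRyu} and the explicit Fast OGDA method \cite{fOGDA} store $O(1)$ vectors and reach residual $\eps$ after $O(\eps^{-1})$ evaluations. For bounded operators, the projected subgradient method reaches accuracy $\eps$ in \eqref{eq:vi} after $O(\eps^{-2})$ evaluations. These exponents cannot be improved by bounds independent of $d$ \cite{NY,YoonRyu}. Smaller exponents are known for methods which use derivatives of highly smooth operators \cite{HighOrder1,HighOrder2}. Cutting plane methods need only $\mathrm{poly}(d)\log(1/\eps)$ evaluations \cite{NOR}, but at least $d^2$ stored numbers.

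Woodworth and Srebro \cite{WS} asked for the tradeoff between memory and evaluations in Lipschitz convex minimization. They also observed that $\Omega(d\log(1/\eps))$ bits are always necessary. It is now known that memory polynomially smaller than $d^2$ forces a number of evaluations which is superlinear in $d$ \cite{MSSV,BZJ1,ChenPeng}. On the algorithmic side, Blanchard, Zhang and Jaillet \cite{BZJ2} obtain, for $1\le k\le d$, a method with $O(\frac{d^2}{k}\log\frac1\eps)$ bits and $(O(\frac dk\log\frac1\eps))^k$ evaluations. With linear memory this count is exponential in $d$.

For the related feasibility problem, in which only a separation oracle is given, Blanchard \cite{Blanchard} proved that the subgradient method is essentially optimal among methods with nearly linear memory. For $\eps\ge\exp(-d^{o(1)})$ and $0\le\delta\le1/4$, a randomized method needs either $d^{1+\delta}$ bits or $d^{-2\delta}\eps^{-2(1-4\delta)+o(1)}$ queries. We are not aware of an earlier method for general nonsmooth convex minimization with $d^{2-\delta}\,\mathrm{polylog}(1/\eps)$ bits and $\mathrm{poly}(d)\,\eps^{-c}$ evaluations for arbitrarily small $c>0$.

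\subsection{Our work}

We use the model of \cite{WS}, with fresh randomness at every step.

\begin{tcolorbox}
\textbf{Explicit methods with $m$ bits of memory}: the state is a string of $m$ bits. At each step the method draws fresh random variables and chooses a point $z\in\B$ as a function of these and of the state. It receives $V(z)$, and computes a new state from the old state, the random variables and $V(z)$. Nothing else is carried to the next step. The output is a function of the last state.

\smallskip
Here $V:\B\to\B$ is a fixed monotone map, so repeating a query gives the same answer. Only memory and evaluations of $V$ are counted.
\end{tcolorbox}

Put $L:=\log_2(2d/\eps)$. For every integer $p\ge1$, Theorem \ref{th:main} computes a Tikhonov regularized solution, that is, one implicit step with parameter up to $1/\eps$, to distance $\eps$ with
\begin{equation}\label{eq:bounds}
O(pdL)\ \text{ bits}\qquad\text{and}\qquad (dL)^{O(p)}\,\eps^{-1/p}\ \text{ evaluations}.
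\end{equation}
The same bounds follow for \eqref{eq:vi}, for nonsmooth convex minimization, for the residual of a Lipschitz operator, and for linearly constrained problems. For fixed $p$ the memory has the smallest possible order.

\begin{remark}
The choice $p=\bigl\lceil\sqrt{\log(1/\eps)/\log(dL)}\,\bigr\rceil$ gives
\[
O(dL^{3/2})\ \text{ bits}\qquad\text{and}\qquad (dL)^{O(1)}\exp\Bigl(O\bigl(\sqrt{\log(dL)\log(1/\eps)}\bigr)\Bigr)\ \text{ evaluations}.
\]
At accuracy $\eps=d^{-A}$, with $A\ge1$ fixed, this is $d^{O(\sqrt A)}$ evaluations, whereas the subgradient method needs $d^{2A}$. Thus the lower bound of \cite{Blanchard} does not extend to convex minimization, not even with a smaller positive exponent. There is no contradiction, since the answers of a separation oracle need not come from a fixed monotone map.
\end{remark}

\begin{remark}
The constants hidden in \eqref{eq:bounds} are very large, so the result is one of complexity and not a practical method. We do not obtain linear convergence. Whether $\mathrm{poly}(d,\log(1/\eps))$ evaluations are possible with nearly linear memory is left open.
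\end{remark}

Several ingredients are borrowed. Dilating the space to improve conditioning goes back to Shor \cite{Shor}, and Gaussian smoothing is standard \cite{DBW}. Our use of the resolvent at a random point is inspired by the differentiability theorem of Mignot \cite{Mignot}. The averaging of monotonicity inequalities is a form of the transportation formula for enlargements \cite{BSS}. The truncation in Section \ref{sec:algorithm} rests on the homogenization of Andersen and Ye \cite{AY}. Lemma \ref{lem:select} adapts the exchange argument for barycentric spanners \cite{AK}. Solving linear systems in linear space by modular arithmetic is known; see \cite{LNY} for much faster algorithms than the one we need. What is new is the way of storing a preconditioner in Theorem \ref{th:step}, and its recursive use.

\section{A preconditioner which fits in linear memory}

\subsection{Routines and their parameters}

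Norms are Euclidean or operator norms, $\B_R:=R\B$, and $\sym A:=(A+A^\top)/2$. The letter $C$ denotes absolute constants which may change from line to line.

Fix a precision $\ell$. Let $[x]$ be obtained by rounding each coordinate of $x$ toward zero to the grid $2^{-\ell}\mathbb Z$. Then $\|[x]\|\le\|x\|$ and $\|[x]-x\|\le\nu:=\sqrt d\,2^{-\ell}$. A \emph{routine} is a deterministic subprogram which computes a map $U$ with values in the grid and with $U(x)=U([x])$. When one routine calls another, the memory used inside the call is counted separately. All arguments will have norm $2^{O(\ell)}$, so a vector occupies $O(d\ell)$ bits.

\begin{definition}\label{def:parameters}
Let $U$ be a routine, let $z_*\in\R^d$, and put $\Delta_U(x):=\ip{U(x)}{x-z_*}$. The pair $(U,z_*)$ \emph{has parameters $(M,R,H,\eta)$ and type $\theta\in\{0,1\}$ on a set $X$} if $\|z_*\|\le R$ and there is a matrix $N$ with $\|N\|\le M$ such that, for all $x,x'\in X$,
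\begin{align}
\|U(x)\|&\le H(1+\|x\|),\tag{P1}\label{P1}\\
\ip{U(x)-U(x')}{x-x'}&\ge-\eta(1+\|x\|^2+\|x'\|^2),\tag{P2}\label{P2}\\
\Delta_U(x)&\ge-\eta(1+\|x\|^2),\tag{P3}\label{P3}\\
\|U(x)-Nx\|&\le\theta\ip{U(x)}{x}+M\bigl(1+\|x\|^2/R^2\bigr).\tag{P4}\label{P4}
\end{align}
\end{definition}

The method knows neither $z_*$ nor $N$. The number $\eta$ accounts for rounding, and $H$ is a crude bound which only affects costs. Condition \eqref{P4} says that $U$ is of moderate size near the origin, at unit scale, while the solution may be as far away as $R$. Thus $R$ acts as a condition number.

\subsection{Reduction of the condition number}

\begin{theorem}\label{th:step}
There are absolute constants $c$ and $M_*$ with the following property. Suppose that $(U,z_*)$ has parameters $(M,R,H,\eta)$ and either type on $\R^d$, where $M$ is an integer and
\[
\max\{M_*,d\log_2H\}\le M\le R\le H,\qquad \eta+\nu\le H^{-c}.
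\]
A randomized procedure with $O(d\ell)$ bits and at most $(H\ell)^c$ calls to $U$ produces $O(d\ell)$ bits which describe a point $\hat a\in\B_{H^4}$ and a symmetric matrix $T$ with $M^{-9}I\preceq T\preceq RI$. Put
\[
U^+(w):=\bigl[\,T\,U(\hat a+T[w])\,\bigr],\qquad z_*^+:=T^{-1}(z_*-\hat a),\qquad \eta^+:=H^c(\eta+\nu).
\]
The following statements are true:
\begin{enumerate}[\rm(i)]
\item $U^+$ is a routine which uses $O(d\ell)$ bits and at most $(d\ell)^c$ calls to $U$. The point $[\hat a+T[w]]$ can be computed at the same cost.
\item $\Delta_U(\hat a+T[w])\le\Delta_{U^+}(w)+\eta^+(1+\|w\|^2)$ for all $w$.
\item With probability at least $1-1/M$, the pair $(U^+,z_*^+)$ has type $1$ and parameters
\[
\bigl(M^{14},\ M^{15}R^{4/5},\ H^{16},\ \eta^+\bigr)\quad\text{on }\R^d.
\]
\end{enumerate}
\end{theorem}

The essential point is that the cost in (i) does not contain a power of $H$. The preconditioner is expensive to find, but cheap to use.

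\begin{proof}
\textbf{Sketch of the proof.}
We smooth $U$ at a small scale and apply a resolvent to a random point. At the resulting point $y$, the smoothed operator is steep in all directions in which $U$ becomes steep within a much larger distance. These directions can therefore be read from values of $U$ very close to $y$. The relevant values may occur with small probability, but $d$ of them suffice, and each can be specified by its index in a pseudorandom list. Monotonicity localizes $z_*$ in these directions, and we dilate the remaining ones.

\medskip\noindent\textbf{Conventions.}
Put
\[
\sigma:=\frac1{4M},\qquad \kappa:=\frac{2M}{R^2},\qquad \rho:=\lfloor R^{1/5}\rfloor,\qquad r:=\rho^2,\qquad\lambda:=\rho^4 .
\]
Then $d\le M$, $\rho\ge R^{1/5}/2$ and $\lambda\kappa\le1$. Let $\xi$ be a standard Gaussian vector, and let $\zeta$ be independent of it and uniform on $\B$. Gaussian concentration gives
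\begin{equation}\label{eq:tail}
\mathbb P(\|\sigma\xi\|>1/4)\le e^{-M^2/8}\le H^{-M/8}.
\end{equation}
We call a quantity \emph{negligible} if it is bounded by $H^{-k}$, where the absolute constant $k$ can be made as large as needed. Three kinds of negligible quantities occur: $H^{C-c_1}$, where $c_1$ is an absolute constant fixed first; $H^C(\eta+\nu)^{1/3}$; and expectations over the event in \eqref{eq:tail} of functions bounded by $H^C(1+\|\xi\|)^C$. The last two are controlled by choosing $c$ and $M_*$ after $c_1$.

\medskip\noindent\textbf{The smoothed operator and its resolvent.}
Let $\widetilde U(x):=\E\,U(x+\sigma\xi)$ and $F:=\widetilde U+\kappa\id$. By differentiating the Gaussian density we obtain
\[
D\widetilde U(x)=\sigma^{-1}\E[U(x+\sigma\xi)\xi^\top],
\]
and the first two derivatives of $\widetilde U$ are bounded by $H^C$ on $\B_{2H^4}$. Average \eqref{P2} at $x+\sigma\xi$ and $x+he+\sigma\xi$, where $\|x\|\le H^4$, $\|e\|=1$ and $0<h\le1$. This gives
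\[
\ip{D\widetilde U(x)e}{e}\ge-H^C(\eta h^{-2}+h).
\]
Taking $h=(\eta+\nu)^{1/3}$, we see that $F$ is strongly monotone on $\B_{H^4}$ with modulus $\kappa/2\ge H^{-2}$.

By Brouwer's theorem, a continuous $m$-strongly monotone map $G$ on a ball with center $x_0$ and radius larger than $\|G(x_0)\|/m$ has a zero within distance $\|G(x_0)\|/m$ of $x_0$. Since $\|F(0)\|\le2H$, the map $F$ has a zero $z_F\in\B_{2H^3}$. For the same reason, the resolvent $P(q)\in\B_{H^4}$, defined by
\[
P(q)+\lambda F(P(q))=q,
\]
exists for $\|q\|\le5H^3$. It is continuously differentiable, with
\begin{equation}\label{eq:DP}
DP(q)=\bigl(I+\lambda DF(P(q))\bigr)^{-1},\qquad DP(q)^\top DP(q)\preceq\sym DP(q).
\end{equation}
The maps $P$ and $\id-P$ are nonexpansive. The map $F\circ P=(\id-P)/\lambda$ is strongly monotone with modulus $\frac12\min\{\kappa/2,1/\lambda\}\ge\frac12H^{-2}$. The same is true of
\[
\bar F(a):=\E\,F(P(a+r\zeta))\qquad\text{on }\B_{3H^3}.
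\]
As $\|\bar F(z_F)\|\le r/\lambda\le1$, this map has a zero $a\in\B_{3H^3}$. Define the random vectors
\[
y:=P(a+r\zeta),\qquad z:=y+\sigma\xi,\qquad g:=U(z)+\kappa z .
\]
Then $\E[g\mid\zeta]=F(y)$, $\E g=0$ and $\E z=\E y=a$. By nonexpansiveness,
\begin{equation}\label{eq:sizes}
\|y-a\|\le2r,\qquad \|F(y)\|\le2/r .
\end{equation}

\medskip\noindent\textbf{The procedure.}

\emph{Step 1.} We approximate $a$ and $y$. For $\|q\|\le5H^3$, the point $P(q)$ is the zero of $x\mapsto x+\lambda F(x)-q$. One call $U(x+\sigma\xi)$ gives an estimate of this map. We replace $\xi$ by $0$ on the event in \eqref{eq:tail}, so that the estimate is bounded and has negligible bias. Lemma \ref{lem:sgd}, with $\mathcal H=H^{7(c_1+3)}$, approximates $P(q)$. This provides estimates of $\bar F$, and a second use of the lemma, with $\mathcal H=H^{c_1+3}$, gives an approximation $\hat a$ of $a$. Finally we draw $\zeta$ and compute an approximation $\hat y\in\B_{H^4}$ of $P([\hat a+r\zeta])$. By Markov's inequality, the event
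\[
\mathcal A:=\bigl\{\|\hat a-a\|+\|\hat y-y\|\le H^{-c_1}\bigr\}
\]
has probability at least $1-M^{-2}$.

\emph{Step 2.} There are $2^{O(d\ell)}$ grid points within distance $1/2$ of $\hat y$. Hence, for some $m=O(d\ell)$, we can fix a map $\gamma$ from the field with $2^m$ elements to these points, depending only on $\hat y$, such that the image of the uniform distribution is at negligible total variation distance from the law of $[\hat y+\sigma\xi]$. Let $n$ be the least power of two with $n\ge H^{23}$, and take $2^m\ge n$. Draw two uniform field elements $X,Y$, identify $1,\dots,n$ with distinct field elements, and put
\[
z_i:=\gamma(X+iY),\qquad g_i:=U(z_i).
\]
Given $\hat y$, the points $z_i$ are pairwise independent, and $\|g_i\|\le H^6$. Each $g_i$ can be recomputed from $\hat y,X,Y,i$ with one call to $U$.

\emph{Step 3.} Apply Lemma \ref{lem:select} to $g_1,\dots,g_n$, with $\beta$ a power of two in $(\frac1{2R},\frac1R]$. It returns a matrix $B$, each column of which is specified by an index and a power of two. Set
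\[
Q:=I+\lambda^2BB^\top,\qquad T:=M^{-9}\bigl(I+\rho\,Q^{-1}\bigr).
\]
We store $\hat a,\hat y,X,Y$ and the description of $B$, which takes $O(d\ell)$ bits. We have
\begin{equation}\label{eq:Tnorm}
M^{-9}I\preceq T,\qquad \|T\|\le2M^{-9}R^{1/5}\le\rho .
\end{equation}

An entry of $Q$ is a dyadic number with $O(\ell)$ bits and can be recomputed with $d$ calls to $U$. Lemma \ref{lem:det} therefore gives (i) and the stated cost of the procedure. Without rounding, the change of variables would preserve the inner products in \eqref{P2} and \eqref{P3} exactly. By \eqref{P1} and \eqref{eq:Tnorm}, rounding changes them by at most $H^C\nu$ times the quadratic weights which appear there. This proves (ii), together with \eqref{P1}--\eqref{P3} for $U^+$. It remains to prove \eqref{P4} and the bound on $\|z_*^+\|$.

\medskip\noindent\textbf{An energy estimate.}
Put $\mathcal E:=\E\ip gz$, $\mathcal E_+:=\max\{\mathcal E,0\}$ and $\Phi:=\E\|U(z)-Nz\|$. Since $\E g=0$, condition \eqref{P3} gives
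\[
\mathcal E=\E\ip{g}{z-z_*}\ge\kappa\,\E\ip{z}{z-z_*}-1\ge\frac\kappa2\E\|z\|^2-M-1 .
\]
Also $\E\ip{U(z)}z\le\mathcal E$. Hence \eqref{P4} yields
\[
\Phi\le\mathcal E_++M+\frac\kappa2\E\|z\|^2\le2\mathcal E_++2M+1 .
\]
On the other hand, by \eqref{eq:sizes} and \eqref{eq:tail},
\[
\mathcal E=\E\ip{F(y)}{y-a}+\E\ip{U(z)-Nz}{\sigma\xi}+\sigma^2\tr(N+\kappa I)\le4+\Bigl(\frac\Phi4+1\Bigr)+1 .
\]
Combining the three inequalities, we get
\begin{equation}\label{eq:energy}
\mathcal E\le2M,\qquad\Phi\le7M,\qquad\E\|z\|^2\le4R^2,\qquad\|a\|\le2R .
\end{equation}
Moreover,
\[
g=F(y)+\bigl(U(z)-Nz\bigr)-\E[U(z)-Nz\mid\zeta]+(N+\kappa I)\sigma\xi ,
\]
and therefore
\begin{equation}\label{eq:Eg}
\E\|g\|\le15M .
\end{equation}

\medskip\noindent\textbf{Consequences of monotonicity.}
Write $U_\kappa:=U+\kappa\id$. For fixed $x\in\R^d$, let
\[
D_x:=\ip{U_\kappa(x)-g}{x-z},\qquad e(x):=2\eta(1+\|x\|^2+4R^2).
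\]
We have $\E D_x=\ip{U_\kappa(x)}{x-a}+\mathcal E$. By \eqref{P2}, the negative part of $D_x$ has expectation at most $e(x)/2$. Thus
\begin{equation}\label{eq:Dx}
0\le\E|D_x|\le\ip{U_\kappa(x)}{x-a}+2M+e(x).
\end{equation}
In particular, $\ip g{z-a}\ge-2M-e(z)$. The mean of this variable is $\mathcal E$, so
\begin{equation}\label{eq:gz}
\E|\ip g{z-a}|\le7M .
\end{equation}
Similarly, \eqref{P3} gives $\ip g{z-z_*}\ge-M/2-\eta(1+\|z\|^2)$, and hence $\E|\ip g{z-z_*}|\le4M$. Using \eqref{eq:gz}, \eqref{eq:energy} and $\|z_*-a\|\le3R$, we obtain
\begin{equation}\label{eq:cuts}
\E|\ip{U(z)}{z_*-a}|\le11M+6\kappa R^2=23M .
\end{equation}

Next, let $\chi_1:=\zeta$ and $\chi_2:=\xi/\|\xi\|$. Both have mean zero and norm at most one. Define
\[
A_j:=\E[(z-a)\chi_j^\top],\qquad G_j:=\E[g\chi_j^\top]\qquad(j=1,2).
\]
Expanding $D_x$ gives
\[
\E[D_x\chi_j]=-A_j^\top U_\kappa(x)-G_j^\top(x-a)+\E[\ip g{z-a}\chi_j].
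\]
It follows from \eqref{eq:Dx} and \eqref{eq:gz} that
\begin{equation}\label{eq:frame}
\|A_j^\top U_\kappa(x)+G_j^\top(x-a)\|\le\ip{U_\kappa(x)}{x-a}+9M+e(x)\qquad\forall x\in\R^d .
\end{equation}
Here $A_2=\frac{\sigma\E\|\xi\|}{d}I$, so $\frac1{8M^2}I\preceq A_2\preceq I$. By \eqref{eq:sizes} and \eqref{eq:Eg}, we have $\|G_1\|\le2/r$ and $\|G_2\|\le15M$. Finally, take $j=1$ and $x=z$ in \eqref{eq:frame} and average. This yields
\begin{equation}\label{eq:cross}
\|A_1^\top G_2\|\le\E\|A_1^\top g\|\le\frac2r(2r+1)+11M+1\le12M .
\end{equation}

\medskip\noindent\textbf{One random point sees all the steep directions.}
Let $\varphi(\zeta):=(1-\|\zeta\|^2)/2$, and abbreviate $P':=DP(a+r\zeta)$. Since $\nabla\varphi=-\zeta$ and $\varphi$ vanishes on the unit sphere, integration by parts gives
\[
A_1=\E[y\zeta^\top]=r\,\E[\varphi P'].
\]
By \eqref{eq:DP}, the matrix $S:=r^{-1}\sym A_1=\E[\varphi\sym P']$ is positive definite. The nonnegative variable $\varphi\tr(S^{-1}\sym P')$ has mean $d$, and $\mathbb P(\varphi<\frac1{2dM^2})\le M^{-2}$. Hence, except with probability $2M^{-2}$,
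\begin{equation}\label{eq:markov}
\sym P'\preceq2d^2M^4S\preceq M^7S .
\end{equation}

Now consider $\hat J:=\frac1{n\sigma^2}\sum_{i}g_i(z_i-\hat y)^\top$. Condition on the outcome of Step 1, and assume that $\mathcal A$ holds. The mean of $\hat J$ then differs negligibly from $D\widetilde U(y)$. The terms $\sigma^{-2}g_i(z_i-\hat y)^\top$ are pairwise independent and have Frobenius norm at most $H^9$. By Chebyshev's inequality, $\|\hat J-D\widetilde U(y)\|\le1/\lambda$ except with probability $M^{-2}$. Lemma \ref{lem:select}(i) gives, for every $u$,
\[
\|\hat J^\top u\|\le\frac{8M^2}{n}\sum_i|\ip{g_i}u|\le40M^2\sqrt d\,\|B^\top u\|\le M^3\|B^\top u\| .
\]
Since $\lambda\kappa\le1$, we deduce
\[
\|(I+\lambda DF(y))^\top u\|\le3\|u\|+M^3\lambda\|B^\top u\|\le2M^3\ip{Qu}u^{1/2}.
\]
Inverting this inequality between quadratic forms, and using \eqref{eq:DP} and \eqref{eq:markov}, we arrive at
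\[
Q^{-2}\preceq Q^{-1}\preceq4M^6P'^\top P'\preceq4M^{13}S .
\]
As $r=\rho^2$, it follows that $\rho^2\|Q^{-1}u\|^2\le4M^{13}\|A_1^\top u\|\,\|u\|$. Consequently,
\[
\|Tu\|^2\le6M^{-5}\bigl(\|A_1^\top u\|^2+\|u\|^2\bigr)\le\tfrac14\bigl(\|A_1^\top u\|^2+\|A_2^\top u\|^2\bigr).
\]
Thus the matrices $X_j:=A_j^\top(A_1A_1^\top+A_2A_2^\top)^{-1}T$ satisfy
\begin{equation}\label{eq:factor}
T=A_1X_1+A_2X_2,\qquad\|X_1\|,\|X_2\|\le\tfrac12 .
\end{equation}

\medskip\noindent\textbf{Localization of the solution.}
On $\mathcal A$, the conditional mean of $|\ip{g_i}{z_*-a}|$ given Step 1 exceeds $\E[|\ip{U(z)}{z_*-a}|\mid\zeta]$ only by a negligible amount. The logarithmic factor $d\log_2(2H^6/\beta)$ in Lemma \ref{lem:select}(ii) is at most $10M$. That lemma and \eqref{eq:cuts} give
\[
\E\bigl[\mathbf 1_{\mathcal A}\|B^\top(z_*-a)\|\bigr]\le3\sqrt d+10M\cdot24M\le250M^2 .
\]
So, on $\mathcal A$ and except with probability $M^{-2}$, we have $\|B^\top(z_*-a)\|\le M^5$.

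If $s^2$ is an eigenvalue of $BB^\top$, with $s\ge0$, the corresponding eigenvalue of $(I+\rho Q^{-1})^{-1}$ is
\[
\frac{1+\lambda^2s^2}{1+\lambda^2s^2+\rho}\le\frac1\rho+\min\{1,\lambda^2s^2\}\le\frac1\rho+\lambda s .
\]
Therefore
\[
\|z_*^+\|\le M^9\Bigl(\frac{3R}\rho+\lambda M^5+\|\hat a-a\|\Bigr)\le M^{15}R^{4/5}=:R^+ .
\]

\medskip\noindent\textbf{The new inequality \eqref{P4}.}
Let $N^+:=-(G_1X_1+G_2X_2)^\top T$. We have $\|G_1^\top T\|\le2$ by \eqref{eq:Tnorm}, and $\|G_2^\top T\|\le14M$ by \eqref{eq:cross} and \eqref{eq:factor}. Hence $\|N^+\|\le15M$.

Take $x=a+Tw$ in \eqref{eq:frame}. Apply $X_j^\top$ to the vector on the left, and add the results for $j=1,2$. Then replace $U_\kappa$ by $U$. This gives
\[
\|TU(x)-N^+w\|\le\ip{TU(x)}w+\kappa\|x\|\,\|Tw\|+\kappa\|Tx\|+9M+e(x).
\]
By $\|a\|\le2R$ and \eqref{eq:Tnorm},
\[
\kappa\|x\|\,\|Tw\|+\kappa\|Tx\|\le\kappa\bigl(5R^2+2\|Tw\|^2\bigr)\le10M+16M^{13}\frac{\|w\|^2}{(R^+)^2}.
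\]
The routine $U^+$ evaluates $U$ at $\hat a+T[w]=a+Tw'$, where $\|w'-w\|\le\nu+M^9H^{-c_1}$. Apply the last two inequalities to $w'$. The term $e(x)$, the replacement of $w'$ by $w$, and the final rounding contribute only a negligible multiple of $1+\|w\|^2$. Since $R^+\le H^{16}$, we conclude that
\[
\|U^+(w)-N^+w\|\le\ip{U^+(w)}w+M^{14}\bigl(1+\|w\|^2/(R^+)^2\bigr).
\]
The exceptional events have total probability at most $5M^{-2}\le1/M$. This proves (iii).
\end{proof}

\section{The explicit algorithm}\label{sec:algorithm}

\subsection{Memory and number of evaluations}

We use the following form of the theorem of Debrunner and Flor \cite{DF}. If $V:\B\to\R^d$ is monotone and $\phi:\B\to\R^d$ is continuous, then some $z\in\B$ satisfies $\ip{V(u)-\phi(z)}{u-z}\ge0$ for all $u\in\B$. Thus, for $\mu>0$, there is $z_\mu\in\B$ with
\begin{equation}\label{eq:zmu}
\ip{V(u)+\mu z_\mu}{u-z_\mu}\ge0\qquad\forall u\in\B .
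\end{equation}
This point is unique, as one sees by testing two candidates at their midpoint. If $V+\mu\id$ has a zero in $\B$, that zero is $z_\mu$.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $d,p\ge1$ be integers, let $0<\eps\le1/2$ and $\eps\le\mu\le1$, and put $L=\log_2(2d/\eps)$. There is an explicit method with at most $CpdL$ bits of memory and at most
\[
(dL)^{Cp}\,\eps^{-1/p}
\]
evaluations which, for every monotone $V:\B\to\B$, returns with probability at least $2/3$ a point $\bar z\in\B$ such that $\|\bar z-z_\mu\|\le\eps$.
\end{theorem}

Repeated use of Theorem \ref{th:step} alone would make $H$ too large. The next lemma restores a good global bound, and turns a small condition number into a gain in accuracy.

\begin{lemma}\label{lem:truncate}
There is an absolute constant $c$ with the following property. Suppose that $(U,z_*)$ has parameters $(M,R,H,\eta)$ and type $1$ on $\B_R$. Assume that $1\le M,R,K\le H$, $H\ge2$ and $\eta+\nu\le H^{-c}$, and put
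\[
\Gamma:=\frac K{100MR^2},\qquad z_*':=\frac KRz_*,\qquad\eta':=H^c(\eta+\nu).
\]
There is a routine $U'$ on $\R^d$, which uses $O(d\ell)$ bits and $O(\ell)$ calls to $U$ at points of $\B_R$, such that:
\begin{enumerate}[\rm(i)]
\item $\|U'(w)\|\le1+\|w\|/K$, and $(U',z_*')$ satisfies \eqref{P2} and \eqref{P3} on $\R^d$ with $\eta'$ in place of $\eta$.
\item From any $w$ one can compute, at the same cost, a random point $x\in\B_R$ with
\[
\E\,\Delta_U(x)\le\Gamma^{-1}\Delta_{U'}(w)+\eta'(1+\|w\|^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $w$, let $y:=R[w]/K$, and let $y_0$ be its projection onto $\B_R$. Write $\psi(x):=\ip{U(x)}x$. We define a point $\hat y$ on the segment $[0,y_0]$, a vector $g$ and a random point $x$, by distinguishing three cases.
\begin{enumerate}[(a)]
\item If $\psi(y_0)\le M$ and $y_0=y$, put $x=\hat y=y$ and $g=U(y)$.
\item If $\psi(y_0)\le M$ and $y_0\ne y$, put $x=\hat y=y_0$ and $g=U(y_0)+R^{-2}(M-\psi(y_0))\,y_0$.
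\item If $\psi(y_0)>M$, use $\psi(0)=0$ and bisection to find $x_1,x_2\in[0,y_0]$ with $\|x_1-x_2\|\le\nu$ and $\psi(x_1)\le M<\psi(x_2)$. Let $x$ take these two values with the probabilities for which $\E\psi(x)=M$. Put $\hat y=x_2$ and $g=\E\,U(x)$.
\end{enumerate}
Write $y=t\hat y$ with $t\ge1$, taking $t=1$ in case (a), and define
\[
U'(w):=\Bigl[\frac{t\,g}{100MR}\Bigr].
\]

Let $e:=H^C(\eta+\nu)\le1/2$, for a suitable constant $C$, and put $s:=\ip g{\hat y}$. We always have $s\le M+e$, and in cases (b) and (c) we have $|s-M|\le e$. The term added in case (b) is an outer normal to $\B_R$. Thus \eqref{P1}--\eqref{P3} give, for any two inputs,
\begin{equation}\label{eq:pair}
\ip{g-g'}{\hat y-\hat y'}\ge-e,\qquad\ip g{\hat y-z_*}\ge\E\Delta_U(x)-e,\qquad\E\Delta_U(x)\ge-e .
\end{equation}

On $\B_R$, condition \eqref{P4} reads $\|U(x)-Nx\|\le\psi(x)+2M$. In particular $\psi\ge-2M$, and in all three cases
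\[
\|g\|\le M(\|\hat y\|+6).
\]
In cases (b) and (c) we have $M/2\le s\le\|g\|\,\|\hat y\|$, which forces $\|\hat y\|\ge1/14$. Hence $t\le\max\{1,14\|y\|\}$ and $\|tg\|\le100M(1+\|y\|)$. This gives the bound on $\|U'\|$.

For two inputs we have the identity
\[
\ip{tg-t'g'}{y-y'}=tt'\ip{g-g'}{\hat y-\hat y'}+(t-t')(ts-t's').
\]
If $t>t'$, then $t>1$, so $ts-t's'\ge(t-t')M-2te$. By \eqref{eq:pair}, the left side is at least $-3e\max\{t,t'\}^2$. Likewise, since $s\ge0$ whenever $t>1$,
\[
\ip{tg}{y-z_*}=t\ip g{\hat y-z_*}+t(t-1)s\ge\E\Delta_U(x)-2te .
\]
Before rounding, the inner products for $U'$ equal $\Gamma$ times the left sides of the last two displays. Rounding adds at most $H^C\nu$ times the quadratic weights in \eqref{P2} and \eqref{P3}. This proves (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\textbf{Choice of the parameters.}
Let $C_1:=72\cdot14^5$. Let $C_2\ge1$ be an absolute constant such that the procedure of Theorem \ref{th:step} makes at most $(K\ell)^{C_2}$ calls whenever $H\le K^{16^4}$. For a sufficiently large absolute constant $C_0$, put
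\[
M_0:=\lceil C_0dL\rceil,\qquad K:=\max\bigl\{M_0^{C_1},\lceil\eps^{-1/(C_2p)}\rceil\bigr\},\qquad D:=\Bigl\lceil\frac{4\log(20K/\eps^3)}{\log K}\Bigr\rceil .
\]
Then
\[
D=O(p),\qquad D\log K=O(L),\qquad M_0\ge\max\{M_*,\,d\log_2K,\,30D\},\qquad K^{1-D/4}\le\frac{\eps^3}{20}.
\]
We take $\ell:=\lceil C_3D\log_2K\rceil=O(L)$, where $C_3$ is a large absolute constant.

\medskip\noindent\textbf{The chain of routines.}
On $\B$, define $U_0(x):=[V([x])+\mu[x]]$, with distinguished point $z_\mu$. By \eqref{eq:zmu},
\begin{equation}\label{eq:start}
\Delta_{U_0}(x)\ge\mu\|x-z_\mu\|^2-C\nu .
\end{equation}
Since $\|U_0\|\le2$, the pair $(U_0,z_\mu)$ has parameters $(4,1,K,C\nu)$ and type $1$ on $\B$, with $N=0$. Apply Lemma \ref{lem:truncate} to it. The gain is $\Gamma=K/400\ge K^{1/4}$.

Every routine produced by that lemma has parameters $(M_0,K,K,\eta)$ and type $0$ on $\R^d$, with $N=0$ and the current error $\eta$. We apply Theorem \ref{th:step} to it five times in succession. The inequalities $d\log_2H\le M\le R\le H$ are preserved by each application. If all five succeed, the resulting pair has type $1$, with
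\[
M=M_0^{14^5},\qquad R\le M^2K^{(4/5)^5}\le M^2K^{1/3},\qquad H=K^{16^5}.
\]
We then apply Lemma \ref{lem:truncate} again. Since $K\ge M^{72}$, the gain is
\[
\Gamma\ge\frac{K^{1/3}}{100M^5}\ge K^{1/4}.
\]
We repeat this cycle until the lemma has been used $D$ times.

The chain contains at most $6D$ routines. Passing from one to the next multiplies $\eta+\nu$ by at most $K^C$. Therefore, if $C_3$ is large enough, all errors stay below $K^{-k}\eps^3$ for any prescribed absolute constant $k$. In particular, the smallness hypotheses on $\eta+\nu$ hold throughout. Every truncation calls its predecessor only inside $\B_R$, so all arguments which occur have norm at most $K^C$.

All applications of Theorem \ref{th:step} succeed with probability at least $1-5D/M_0\ge5/6$. If a run ever exceeds the budgets computed below, it is stopped and returns $0$.

\medskip\noindent\textbf{The output.}
Suppose that all applications succeed. For the last routine $U$ we have $\Delta_U(0)\le K$, because $\|U(0)\|\le1$ and its distinguished point has norm at most $K$. Starting from $0$, pass down the chain by means of Theorem \ref{th:step}(ii) and Lemma \ref{lem:truncate}(ii), rounding each point to the grid. These roundings change $\Delta$ by at most $K^C\nu$. We obtain a random point $\bar z\in\B$, and \eqref{eq:start} gives
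\[
\mu\,\E\|\bar z-z_\mu\|^2\le K^{1-D/4}+\frac{\eps^3}{20}\le\frac{\eps^3}{10}.
\]
As $\mu\ge\eps$, Markov's inequality shows that $\|\bar z-z_\mu\|\le\eps$ with conditional probability at least $9/10$. The overall probability of success is at least $3/4$.

\medskip\noindent\textbf{The cost.}
Each routine needs $O(d\ell)$ bits for its description and for its own work, and at most one call of each routine is active at a time. The procedure which constructs the next routine needs another $O(d\ell)$ bits. The total memory is $O(Dd\ell)=O(pdL)$.

One call to any routine in the chain costs at most $(d\ell)^{CD}$ evaluations of $V$. The constructions are carried out one after another, so their costs add. The total number of evaluations is at most
\[
CD\,(K\ell)^{C_2}(d\ell)^{CD}\le(dL)^{Cp}\eps^{-1/p}. \qedhere
\]
\end{proof}

\subsection{Monotone equations and convex minimization as particular cases}

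\begin{corollary}
Take $\mu=\eps$ in Theorem \ref{th:main}. With probability at least $2/3$, the output $\bar z$ has the following properties.
\begin{enumerate}[\rm(i)]
\item $\sup_{u\in\B}\ip{V(u)}{\bar z-u}\le2\eps$.
\item Suppose that $V$ is the restriction of a continuous monotone operator on $\R^d$ which has a zero in $\B$. If $\omega$ is a modulus of continuity of $V$ on $\B$, then $\|V(\bar z)\|\le\eps+\omega(\eps)$.
\item If $f$ is convex and $1$-Lipschitz on $\B$, and $V$ is a selection of its subgradients, then $f(\bar z)-\min_\B f\le2\eps$.
\item Let $f$ be convex and continuously differentiable, and let
\[
V(x,\lambda)=\bigl(\nabla f(x)+A^\top\lambda,\ b-Ax\bigr).
\]
Suppose that $\|V\|\le1$ on $\B$, and that the problem $\min\{f(x):Ax=b\}$ has a primal-dual solution $(x_*,\lambda_*)\in\B$. Then $\bar z=(\bar x,\bar\lambda)$ satisfies
\[
\|A\bar x-b\|\le2\eps,\qquad|f(\bar x)-f(x_*)|\le2\eps .
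\]
\end{enumerate}
\end{corollary}

\begin{proof}
Assume that $\|\bar z-z_\eps\|\le\eps$.

(i) By \eqref{eq:zmu}, $\ip{V(u)}{\bar z-u}\le\eps+\eps\ip{z_\eps}{u-z_\eps}\le5\eps/4$.

(ii) The operator $V+\eps\id$ has a zero on $\R^d$. By monotonicity, its norm is at most that of any zero of $V$, so it equals $z_\eps$. Hence $\|V(z_\eps)\|\le\eps$.

(iii) The minimizer of $f+\frac\eps2\|\cdot\|^2$ over $\B$ satisfies \eqref{eq:zmu}, so it equals $z_\eps$. Thus $f(z_\eps)\le\min_\B f+\eps/2$.

(iv) As in (ii), the point $z_\eps=(x_\eps,\lambda_\eps)$ satisfies
\[
Ax_\eps-b=\eps\lambda_\eps,\qquad \nabla f(x_\eps)=-\eps x_\eps-A^\top\lambda_\eps .
\]
The gradient inequalities at $x_*$ and at $x_\eps$ give
\[
-\eps\le-\ip{\lambda_*}{Ax_\eps-b}\le f(x_\eps)-f(x_*)\le-\eps\ip{x_\eps}{x_\eps-x_*}-\eps\|\lambda_\eps\|^2\le\frac\eps4 .
\]
Evaluating $V$ at $(\pm x,0)$ shows that $\|A\|\le1$ and that $f$ is $1$-Lipschitz on the unit ball. The claim follows from $\|\bar x-x_\eps\|\le\eps$.
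\end{proof}

\appendix
\section{Auxiliary results}

\begin{lemma}\label{lem:det}
Let $\ell\ge\log_2(2d)$. Let $A$ be a nonsingular $d\times d$ matrix and $u$ a vector, whose entries are dyadic numbers with $O(\ell)$ bits and are supplied on request. Each coordinate of $A^{-1}u$ can be computed exactly, as a fraction, with $O(d\ell)$ bits of memory and $(d\ell)^{O(1)}$ requests.
\end{lemma}

\begin{proof}
By scaling and Cramer's rule, it suffices to compute the determinant of an integer matrix $A$ with $O(\ell)$-bit entries. This determinant has $O(d\ell)$ bits.

For a prime $q>d$, compute $\tr A,\dots,\tr A^d$ modulo $q$ by repeatedly multiplying each coordinate vector by $A$. Newton's identities then give $\det A$ modulo $q$. This takes $d^{O(1)}$ requests and $O(d\log q)$ bits.

Run through the primes larger than $d$, maintaining their product and the residue of $\det A$ modulo this product by Chinese remaindering. After $O(d\ell)$ primes, each with $O(\ell)$ bits, the product exceeds twice the Hadamard bound. The determinant is then determined, and all stored integers have $O(d\ell)$ bits.
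\end{proof}

\begin{lemma}\label{lem:sgd}
Let $\mathcal H\ge4$ and $\nu\le\mathcal H^{-13}$. Let $G$ be $\mathcal H^{-1}$-strongly monotone on a ball centered at $0$ of radius at most $\mathcal H$, with a zero $x_*$ in this ball. Suppose that, at every grid point of the ball, we can draw an estimate of $G$ with norm at most $\mathcal H$ and bias at most $\mathcal H^{-6}$. Then $\lceil\mathcal H^9\rceil$ estimates and $O(d\ell)$ bits suffice to find a grid point $x$ of the ball with $\E\|x-x_*\|^2\le\mathcal H^{-2}$.
\end{lemma}

\begin{proof}
Start at $x_0=0$ and iterate $x_{k+1}=[\Pi(x_k-\gamma\hat G_k)]$, where $\Pi$ is the projection onto the ball, $\hat G_k$ is the estimate at $x_k$, and $\gamma=\mathcal H^{-7}$. The numbers $e_k:=\E\|x_k-x_*\|^2$ satisfy
\[
e_{k+1}\le(1-2\gamma/\mathcal H)e_k+4\gamma\mathcal H^{-5}+\gamma^2\mathcal H^2+5\mathcal H\nu\le(1-2\mathcal H^{-8})e_k+10\mathcal H^{-12}.
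\]
After $\lceil\mathcal H^9\rceil$ steps, $e_k\le\mathcal H^2e^{-2\mathcal H}+5\mathcal H^{-4}\le\mathcal H^{-2}$.
\end{proof}

\begin{lemma}\label{lem:select}
Let $g_1,\dots,g_n$ be grid vectors of norm at most $G\ge1$, supplied on request. Let $n$ and $\beta\le1$ be powers of two, and assume that $\log(2dnG/\beta)=O(\ell)$. A randomized procedure with $O(d\ell)$ bits and $n(d\ell)^{O(1)}$ requests finds a nonsingular $d\times d$ matrix $B$. Each column of $B$ is either $\beta$ times a coordinate vector, or of the form $2^kg_i$ with $1/n\le2^k\le2$. Put $Z(u):=\frac1n\sum_i|\ip{g_i}u|$. Then:
\begin{enumerate}[\rm(i)]
\item $Z(u)\le5\|B^\top u\|_1$ for all $u\in\R^d$.
\item For each fixed $u$, $\ \E\|B^\top u\|_1\le\beta\|u\|_1+d\log_2(2G/\beta)\,Z(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $B=\beta I$. Let $\alpha_{ij}:=0$ if $|(B^{-1}g_i)_j|<1$. Otherwise, let $\alpha_{ij}$ be the largest power of two not exceeding $\min\{|(B^{-1}g_i)_j|,2n\}$. While $\sum_i\alpha_{ij}\ge2n$ for some $j$, draw $i$ with probability proportional to $\alpha_{ij}$, and replace the $j$-th column of $B$ by $2g_i/\alpha_{ij}$.

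Only the indices and exponents of the columns are stored. The numbers $\alpha_{ij}$ are recomputed by Lemma \ref{lem:det}. The index $i$ is drawn by choosing a uniform integer between $1$ and $\sum_i\alpha_{ij}$, and scanning the partial sums.

Each replacement at least doubles $|\det B|$, and all columns have norm at most $2G$. Hence there are at most $d\log_2(2G/\beta)$ replacements. Conditionally on the past, a new column $h$ satisfies
\[
\E|\ip hu|\le\sum_{i:\,\alpha_{ij}>0}\frac{\alpha_{ij}}{2n}\cdot\frac2{\alpha_{ij}}\,|\ip{g_i}u|\le Z(u).
\]
Summing over all replacements proves (ii).

At termination no $\alpha_{ij}$ equals $2n$, so $|(B^{-1}g_i)_j|\le2\alpha_{ij}+1$. Therefore $\frac1n\sum_i|(B^{-1}g_i)_j|\le5$ for every $j$. Statement (i) follows from $\ip{g_i}u=\sum_j(B^{-1}g_i)_j(B^\top u)_j$.
\end{proof}

\end{document}
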